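\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathfrak B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\RR}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Conformal nets and relevant perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local scattering operators are constructed for relevant perturbations of
conformal field theories on two-dimensional Minkowski space, at arbitrary
strength of the coupling. Under a phase space condition, the construction
applies to all scalar primary fields of dimension less than $1+\gamma/2$,
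where $\gamma$ is the smallest positive scaling dimension of the theory. It
covers the $\phi_{1,3}$ perturbations of all unitary minimal models, the Ising
field theory with both of its couplings, and the sine-Gordon model in the whole
range $\beta^2<8\pi$. The ultraviolet limit is first established up to phase
factors. These are then fixed by the cohomological method of Buchholz and
Fredenhagen, so that causal factorization holds exactly. For each value of the
coupling constants one obtains a Poincar\'e covariant local net.

\medskip\noindent
\textbf{Keywords:} conformal nets, relevant perturbations, causal factorization
\end{abstract}

\section{Introduction}

Many quantum field theories in two spacetime dimensions are specified by naming
a conformal theory and a field $\phi$ which is added to its action
\cite{Za87,Za89}. The field is scalar and relevant, that is, its scaling
dimension is less than $2$. In Minkowski space this prescription asks for
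unitary operators
\begin{equation}\label{formal}
S(g)=T\exp\Big(i\int d^2z\;g(z)\,\phi(z)\Big),
\end{equation}
labelled by real test functions $g$. They have to obey Bogoliubov's rule
\begin{equation}\label{causal}
S(P+N)\,S(N)^{-1}S(Q+N)=S(P+Q+N)
\end{equation}
whenever the support of $P$ does not meet the causal past of the support of
$Q$. We then write $P\succ Q$. Such operators determine the local observables
of the perturbed theory at constant coupling \cite{BrF}, and \eqref{causal} is
a defining relation of the dynamical C*-algebras \cite{BF19,Re}. But the time
ordered products of $\phi$ are singular, and in general \eqref{formal} is only
a formal power series. We address the problem of turning it into an operator.

\medskip
The rigorous results on perturbed conformal theories rest on special features
of individual models. For the sine-Gordon interaction, of dimension
$\beta^2/4\pi$, there are Euclidean constructions for $\beta^2<4\pi$ \cite{Fr},
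at the free fermion point $\beta^2=4\pi$ \cite{BW} and, with an additional mass
term, for $\beta^2<6\pi$ \cite{GM}. In finite Euclidean volume the ultraviolet
problem has been treated for $\beta^2<8\pi$ \cite{NRS,DH}. In Minkowski space,
scattering operators and local nets were obtained for $\beta^2<4\pi$
\cite{BR,BFR}. The magnetic perturbation of the Ising model was constructed as
a Euclidean lattice limit \cite{CGN}, and an operator algebraic approach to
perturbations by primary fields was begun in \cite{JT}. We know of no earlier
construction for a general class of conformal theories. Nor do we know of one
for the $\phi_{1,3}$ perturbations of the minimal models beyond the Ising
model, or for the sine-Gordon scattering operators with $4\pi<\beta^2<8\pi$.

\medskip
One difficulty is the divergence of the vacuum energy. It sets in at dimension
$1$ and affects more and more orders of perturbation theory as the dimension
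approaches $2$. Buchholz and Fredenhagen met a similar difficulty for kinetic
perturbations of a free field \cite{BF21}, and they avoided the renormalization
altogether. They started from unitaries which were known only up to phases. The
phases by which \eqref{causal} may then fail obey cocycle identities. They
trivialized them with partitions of unity for finitely many regions at a time
and concluded by Tychonoff's theorem. We adopt this strategy. It allows us to
discard multiples of the identity in all estimates.

\medskip
In \cite{BF21} the unitaries were supplied by the theory of Bogoliubov
transformations. Here they have to be constructed. We approximate $\phi$ by
bounded operators, localized at a distance scale $1/\Lambda$, and remove the
frequencies between $\Lambda$ and a small power $\Lambda^a$ in a number of
steps which does not depend on $\Lambda$. Each step consists of dressing
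transformations, as in \cite{Gl}, and of a division into small and large fields,
as is customary in constructive field theory. The large field terms are
controlled by the energy because of diffeomorphism covariance. The remaining
problem is estimated crudely. This costs a small power of $\Lambda$, whereas
two neighboring cutoffs differ by a fixed negative power.

\medskip
The outcome is Theorem~\ref{main}. It provides unitaries satisfying
\eqref{causal} for fields of dimension less than $1+\gamma/2$, where $\gamma$
is the smallest positive scaling dimension of the conformal theory. This is the
range in which power counting requires no counterterms other than multiples of
the identity. It contains every scalar field of dimension at most $1$. It also
contains every relevant scalar field which has the lowest dimension in the
theory. The conformal theory is subject to a phase space condition, which we
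verify for the models named in the abstract. Vacuum states at constant coupling
are not constructed.

\medskip
Section~2 fixes the framework and the cutoff interactions. Section~3 contains
three energy bounds, which are used in Sec.~4 to remove the high frequencies.
In Sec.~5 we take the ultraviolet limit and establish covariance and
factorization up to phases. The phases are fixed in Sec.~6. After some
concluding remarks, the models are treated in an appendix.

\section{Conformal field theory}

We work with a local conformal net $\Oc\mapsto\A(\Oc)$ of von Neumann algebras
on two-dimensional Minkowski space, in the sense of \cite[Sec.~2]{KL}. It is
irreducible and covariant under a positive energy representation of the
M\"obius groups of the two light rays, with vacuum vector $\Omega$. This
representation extends to a projective representation of the conformal
diffeomorphisms, and those acting trivially on $\Oc$ commute with $\A(\Oc)$.

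We write $\omega$ for the vacuum state, $H$ for the Hamiltonian, $B(t,x)$ for
the translates of an operator $B$, and $\partial B=i[H,B]$. Further,
$\Oc_r=\{|t|+|x|<r\}$, $E_\mu$ is the spectral projection of $H$ for $[0,\mu]$,
and
\[
R_\mu=(1+H/\mu)^{-1},\qquad R=R_1 .
\]
The dilation $z\mapsto rz$ induces an automorphism $\delta_r$, and
$\|R_\mu^kBR_\mu^k\|=\|R^k\delta_\mu(B)R^k\|$. The conformal Hamiltonians of the
two light rays are denoted by $D_\pm$. The spectrum of $D=D_++D_-$ consists of
the scaling dimensions.

\medskip
We need two groups of known facts. The first concerns the energy density $T(F)$
at time zero, integrated with a real smooth function $F$ which is constant
outside a compact set \cite{FH}. It is essentially self-adjoint on the smooth
vectors of $D$, and $T(1)=H$. If $\supp F\subset(-r,r)$, it is affiliated with
$\A(\Oc_r)$. If $F$ has a smooth square root, the quantum energy inequality
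\begin{equation}\label{qei}
T(F)+q(F)\geq0,\qquad q(F)=c\int dx\,\big(\partial_x\sqrt F\,\big)^2,
\end{equation}
holds, where $c$ is fixed by the central charges. Now let $F>0$, and let a
primitive $u$ of $1/F$ agree outside a compact set with a single affine
function. Then the unitary $U$ implementing $x\pm t\mapsto u(x\pm t)$ satisfies
\begin{equation}\label{diffeo}
U^*HU=T(F)+q(F).
\end{equation}

The second group concerns the modular operators $\Delta_r$ of
$(\A(\Oc_r),\Omega)$. For self-adjoint $A\in\A(\Oc_1)$ we put
$v(A)=\Delta_1^{1/4}A\Omega$. One has $\|v(A)\|\leq\|A\Omega\|$, and these
vectors are dense in the real space of fixed points of the modular conjugation
$J$. The norm $\|\Delta^{1/4}A\Omega\|$ decreases if the underlying region is
enlarged. Contracting the two light ray coordinates by factors $r_\pm\leq1$
changes $v(A)$ into $r_+^{D_+}r_-^{D_-}v(A)$ \cite{BDL}. In particular, $J$
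commutes with $D_\pm$ and
\begin{equation}\label{radial}
v(\delta_rA)=r^{D}v(A),\qquad 0<r\leq1 .
\end{equation}
Finally, if $A\in\A(\Oc_r)$ is self-adjoint and $A\Omega$ lies in the domain of
$H$, then \cite{Lo}
\begin{equation}\label{bek}
-\langle A\Omega,\log\Delta_r\,A\Omega\rangle
\leq2\pi r\,\langle A\Omega,HA\Omega\rangle .
\end{equation}

\medskip\noindent
\textbf{Standing assumption:}
\begin{itemize}
\item[(i)] $D$ has discrete spectrum with finite multiplicities.
\item[(ii)] For all $\mu,r,\varepsilon>0$ there is a constant $C$ such that
$\|E_\mu XE_\mu\|\leq\varepsilon+C\,\omega(X)$ for all $X\in\A(\Oc_r)$ with
$0\leq X\leq1$.
\end{itemize}
Condition (ii) says that the states of bounded energy are uniformly normal on
each local algebra. It is a weak form of the compactness conditions studied in
\cite{BP}. We denote by $\gamma$ the smallest positive eigenvalue of $D$. Since
the stress tensor has dimension $2$, one has $\gamma\leq2$.

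\medskip
Hermitian scalar primary fields correspond to vectors $v_i=Jv_i$ with
$D_\pm v_i=(d_i/2)\,v_i$. We fix finitely many of them, with dimensions
\begin{equation}\label{range}
0<d_i<1+\gamma/2 .
\end{equation}
Consider the self-adjoint operators which are localized in a compact subset of
$\Oc_1$ and transform smoothly, in norm, under Poincar\'e transformations and
dilations. They form a real vector space whose image under $v$ is dense in the
fixed points of $J$. The spectral subspace $D\leq d_i$ is finite dimensional.
So there is such an operator $A_i$ for which $v(A_i)-v_i$ lies in the spectral
subspace $D>d_i$. We put
\begin{equation}
\phi_{i,\Lambda}=\Lambda^{d_i}\,\delta_{1/\Lambda}(A_i).
\end{equation}
The limit $\phi_i$ of these operators for $\Lambda\to\infty$ is the pointlike
field belonging to $v_i$, as in \cite{FJ}.

If $t\mapsto V(t)$ is a strongly continuous, compactly supported function with
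bounded self-adjoint values, we write $S[V]=T\exp\big(i\int dt\,V(t)\big)$. For
a tuple $g=(g_i)$ of real test functions with compact support, the cutoff
scattering operators are
\begin{equation}\label{cutoff}
S_\Lambda(g)=S[V_{\Lambda,g}],\qquad
V_{\Lambda,g}(t)=\sum_i\int dx\;g_i(t,x)\,\phi_{i,\Lambda}(t,x).
\end{equation}

\section{Energy bounds}

Our first lemma converts bounds by the total energy into bounds by the local
energy. The use of diffeomorphisms for this purpose is taken from
\cite{FH,CTW}. We fix a smooth function $0\leq\vartheta\leq1$ with support in
$(-2,2)$ which is equal to $1$ on $[-1,1]$, and put
$h=T(\vartheta^2)+q(\vartheta^2)\geq0$.

\begin{lemma}\label{local}
(i) If $X\in\A(\Oc_1)$ is self-adjoint and $X\leq H$, then $X\leq h$.

(ii) Let $X_j\in\A(\Oc_\ell+(0,x_j))$, $j=1,\dots,n$, be self-adjoint, where
$|x_j-x_k|\geq4\ell$ for $j\neq k$. If $X_j\leq H+b$ for all $j$, then
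$\sum_jX_j\leq2H+n(b+C/\ell)$. The constant $C$ depends only on the net.
\end{lemma}

\begin{proof}
Let $0\leq\chi\leq1$ be smooth, supported in $(2,5)$ and equal to $1$ on
$[3,4]$. For $0<\varepsilon<1$ put
\[
F_\varepsilon=\big(\vartheta+\varepsilon(1-\vartheta)(1-s\chi)\big)^2 .
\]
This function is equal to $1$ on $[-1,1]$ and to $\varepsilon^2$ outside
$[-2,5]$. Consider $\int dx\,(\varepsilon^2/F_\varepsilon-1)$. The contribution
of $[-2,2]$ lies between $-4$ and $0$. That of $[2,5]$ vanishes for $s=0$ and is
at least $8$ for $s=2/3$. So the integral vanishes for some $s\in[0,2/3]$. For
this value, \eqref{diffeo} applies with a map $u$ which is the identity on
$[-1,1]$. The corresponding unitary commutes with $X$, hence
$X\leq T(F_\varepsilon)+q(F_\varepsilon)$. Letting $\varepsilon\to0$ on the
smooth vectors of $D$, we obtain (i).

Let $\vartheta_j(x)=\vartheta((x-x_j)/\ell)$. By scaling, (i) gives
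$X_j-b\leq T(\vartheta_j^2)+q(\vartheta^2)/\ell$. We sum over $j$ and apply
\eqref{qei} to $F=2-\sum_j\vartheta_j^2$. Since $q(F)$ is a fixed multiple of
$n/\ell$, this proves (ii).
\end{proof}

Next we consider operators which almost annihilate the states of low energy.
Such operators can be integrated over large distances at little cost. For
self-adjoint $Y$, the operator $Y-(1-E_\mu)Y(1-E_\mu)$ has norm at most
$2\|YE_\mu\|$. Therefore
\begin{equation}\label{drop}
\pm Y\leq K(H+\mu)\quad\text{implies}\quad\pm Y\leq2KH+2\|YE_\mu\| .
\end{equation}

\begin{lemma}\label{coercive}
Let $r,\kappa>0$. There is a constant $C$ with the following property. Let
$Y\in\A(\Oc_r)$ be self-adjoint with $\pm Y\leq H+1$, and let $n\geq1$ satisfy
$n\|YE_1\|\leq1$. If $f$ is real and measurable, $|f|\leq1$, and $f$ vanishes
outside an interval of length $n$, then $Y(f)=\int dx\,f(x)Y(0,x)$ satisfies
\[
\pm Y(f)\leq Cn^\kappa H+2n\|YE_1\| .
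\]
\end{lemma}

\begin{proof}
One has $\|Y(f)E_1\|\leq n\|YE_1\|$. By \eqref{drop}, it therefore suffices to
show $\pm Y(f)\leq Cn^\kappa(H+1)$. This is obvious for $\kappa=1$. We assume the
lemma for some $\kappa$ and prove it for $\kappa/2$.

Let $m=\sqrt n$. We cut $f$ into at most $2m$ pieces $f_j$, living on consecutive
intervals of length $m$. By hypothesis,
$\pm Y(f_j)\leq Cm^\kappa H+2m\|YE_1\|$. Each $Y(f_j)$ is localized in a double
cone of radius $\ell=(1+r)m$. The pieces can be distributed into at most $5+4r$
families, within each of which the centers have distance at least $4\ell$.
Applying Lemma~\ref{local}(ii) to each family, we get
\[
\pm Y(f)\leq C'\big(m^\kappa(H+m/\ell)+m^2\|YE_1\|\big)\leq C''n^{\kappa/2}(H+1).
\qedhere
\]
\end{proof}

The third bound concerns the behavior of local operators at low energies. We
begin with a remark. Suppose that all $\partial^nB$ are bounded and that
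$\|R_\mu^k(\partial^nB)R_\mu^k\|\leq c_n\,b\,\mu^n$ for all $n\geq0$. Commuting
$R_\mu^{-(l+k)}$ through $B$, one finds
\begin{equation}\label{moments}
\|R_\mu^{-l}B\,R_\mu^{\,l+2k}\|\leq c_l'\,b,\qquad\text{hence}\qquad
\|B^jR_\mu^{2kj}\|\leq c_j''\,b^j ,
\end{equation}
for all integers $l,j\geq0$. The new constants depend only on $k$ and the $c_n$.

\begin{lemma}\label{scaling}
Let $0\leq\lambda\leq2$. There is a constant $C$ such that
\[
\|R^3\,\delta_r(A)\,R^3\|\leq C\,r^\lambda\,\|A\|,\qquad0<r\leq1,
\]
for all self-adjoint $A\in\A(\Oc_1)$ for which $v(A)$ lies in the spectral
subspace $D\geq\lambda$. If $\omega(A)=0$, this applies with $\lambda=\gamma$.
\end{lemma}

\noindent\textbf{Remark:} Bounds of this kind are usually postulated as phase
space conditions \cite{Bo}. We derive them by an iteration which is familiar
from the theory of transfer operators.

\begin{proof}
Write $|A|=\|R^3AR^3\|$. We first show that for each $\varepsilon>0$ there is a
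$C_\varepsilon$ such that, for all self-adjoint $A\in\A(\Oc_1)$,
\begin{equation}\label{ehrling}
\|E_1AE_1\|\leq\varepsilon\,|A|+C_\varepsilon\|v(A)\| .
\end{equation}
We normalize $|A|=1$ and denote by $c$ constants which are independent of $A$ and
$\varepsilon$. Let $B=\int dt\,\rho(t)A(t,0)\in\A(\Oc_2)$, where $\rho\geq0$ is
smooth, even, supported in $(-1,1)$, and has integral $1$. The Fourier transform
of $\rho$ has no zero in $[-1,1]$. So $E_1AE_1$ is recovered from $E_1BE_1$ by
convolution with an integrable function, and $\|E_1AE_1\|\leq c\|BE_1\|$.

By \eqref{moments}, the norms of $B^2E_1$, $B\Omega$ and $HB\Omega$ are at most
$c$. Let $B'$ be the part of $B$ belonging to the spectral interval $[-K,K]$.
Then $\|(B-B')E_1\|\leq c/K$. The standing assumption, applied to $B'^2/K^2$,
gives $\|B'E_1\|\leq1/K+C_K\|B\Omega\|$.

It remains to estimate $\|B\Omega\|$. Since
$\|\Delta_2^{1/2}B\Omega\|=\|B\Omega\|$, the positive part of $\log\Delta_2$ has
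expectation at most $c$ in the vector $B\Omega$. By \eqref{bek}, the same is then
true of the negative part. Splitting the spectrum of $\log\Delta_2$ at $-K'$, we
obtain
\[
\|B\Omega\|^2\leq c/K'+e^{K'/2}\|\Delta_2^{1/4}B\Omega\|^2
\leq c/K'+e^{K'/2}\|v(A)\|^2 .
\]
Choosing first $K$ and then $K'$ large proves \eqref{ehrling}.

Now let $\ell\geq2$. One has
$|\delta_{1/\ell}A|=\|(1+\ell H)^{-3}A(1+\ell H)^{-3}\|$, and
$(1+\ell H)^{-1}\leq(2/\ell)R$ on the range of $1-E_1$. Thus
\[
|\delta_{1/\ell}A|\leq\|E_1AE_1\|+2(2/\ell)^3|A|
\leq3(2/\ell)^3|A|+C_\ell\|v(A)\| .
\]
We fix $\ell$ such that $3(2/\ell)^3\leq\ell^{-\lambda}/2$. By \eqref{radial},
the numbers $a_n=\ell^{n\lambda}|\delta_{\ell^{-n}}A|$ then satisfy
$a_{n+1}\leq a_n/2+C\|v(A)\|$. So they are bounded by a multiple of $\|A\|$.
Since $|\delta_rA|$ increases with $r$, the statement follows.
\end{proof}

\section{Removal of high frequencies}

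In this section we fix a number $d$ with $0<d<1+\gamma/2$, a number $0<a<1$ and
an arbitrarily large integer $M$. All operators depend on $\Lambda$, and the
symbol $O$ refers to $\Lambda\to\infty$. We pass from the scale $\Lambda$ to the
scale $\Lambda^a$ in $j_*$ steps, each of ratio $L=\Lambda^{(1-a)/j_*}$. The
integer $j_*$ is independent of $\Lambda$ and so large that
\begin{equation}\label{room}
L^{10}\leq\mu^{2-d}\qquad\text{for all }\mu\geq\Lambda^a .
\end{equation}

A \emph{density at scale $\mu$} is a self-adjoint operator
$B\in\A(\Oc_{C/\mu})$ whose norm is polynomially bounded in $\Lambda$, where $C$
does not depend on $\Lambda$. An \emph{interaction} is a finite sum
\begin{equation}\label{interaction}
V(t)=\sum_\iota\int dx\;f_\iota(t,x)\,B_\iota(t,x).
\end{equation}
Here the $B_\iota$ are densities and the $f_\iota$ are real test functions which
do not depend on $\Lambda$. The $f_\iota$ may depend smoothly on a parameter $p$
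in a compact cube, with supports in a fixed compact set. All estimates are
uniform in $p$. Two interactions are \emph{equivalent} if their operators $S[V]$
agree up to a phase factor and an error of norm $O(\Lambda^{-M})$.

\medskip\noindent
\textbf{Definition:} A density $B$ at scale $\mu$ is \emph{regular} if
\begin{itemize}
\item[(R1)] $\|\partial^nB\|=O(L\mu^{d+n})$ for all $n\geq0$,
\item[(R2)] there is a $k$ such that $\|R_\nu^kBR_\nu^k\|=O(\nu^d)$, uniformly
for $\Lambda^a\leq\nu\leq\mu$.
\end{itemize}
It is \emph{dormant} if
\begin{itemize}
\item[(D1)] for each $n$ there is a $k$ such that
$\|BR_\mu^k\|=O(\Lambda^{-n})$,
\item[(D2)] $\pm B\leq O(\Lambda^\kappa)\,L^{-1}\mu\,(H+\mu)$ for all
$\kappa>0$.
\end{itemize}
An interaction is \emph{of type $\mu$} if each of its densities is regular or
dormant at scale $\mu$.

\medskip
The dormant densities are the large field terms. Let $B$ be one of them, and let
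$f$ be uniformly bounded with support in a fixed compact set. After rescaling by
$\mu$, Lemma~\ref{coercive} gives
\begin{equation}\label{dormant}
\pm\int dx\,f(x)B(0,x)\leq O(\Lambda^\kappa)\,L^{-1}H+O(\Lambda^{-n})
\qquad\text{for all }\kappa,n>0 .
\end{equation}

\begin{lemma}\label{step}
Let $\mu\leq\Lambda$ and $\mu'=\mu/L\geq\Lambda^a$. Every interaction of type
$\mu$ is equivalent to an interaction of type $\mu'$.
\end{lemma}

\noindent\textbf{Technical remark:} In the proof we expand test functions in
Taylor series over distances $O(1/\mu')$. We also convolve them with
$\rho'=\mu'\rho(\mu'\,\cdot)$. Here $\rho=\rho_0*\rho_0$, and $\rho_0$ is a real
test function on $\RR$ with integral $1$ and many vanishing moments. Since
$\mu'\geq\Lambda^a$, the errors in both operations are smaller than any
prescribed power of $1/\Lambda$ if the orders are high enough. All norms are
polynomially bounded, and $\|S[V]-S[V']\|\leq\int dt\,\|V(t)-V'(t)\|$. So these
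errors may be omitted. We write $\Sc B=\int d\tau\,\rho'(\tau)B(\tau,0)$. One has
$\Sc=\Sc_0^2$, where $\Sc_0$ is defined in the same way by $\rho_0$.

\begin{proof}
\emph{Step 1: Spatial averaging.} We replace each dormant density $B$ by
$\int dx\,\rho'(x)B(0,x)$. By the preceding remark, this yields an equivalent
interaction. The new densities are localized at scale $\mu'$. They satisfy (D1) at
scale $\mu$ and, by \eqref{dormant}, they satisfy
\begin{equation}\label{D3}
\pm B\leq O(\Lambda^\kappa)\,L^{-1}\mu'\,(H+\mu)\qquad\text{for all }\kappa>0 .
\end{equation}
We call densities with these three properties \emph{averaged}.

\medskip
\emph{Step 2: Dressing.} A density $B$ at scale $\mu'$ is said to have
\emph{size $b$} if $\|\partial^nB\|=O(b\mu^n)$ for all $n\geq0$. The regular
densities have size $b_0=L\mu^d$, and $\Sc$ preserves sizes. Let $V$ be an
interaction whose densities are averaged or of size $b_0$. Let $V'$ be a part of
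$V$ whose densities have size $b\leq b_0$. Summing over the terms of $V'$, we put
\[
W(t)=\sum_\iota\int d\tau\,\rho'(\tau)\int_0^\tau du\int dx\;
f_\iota(t-\tau+u,x)\,B_\iota(t+u,x).
\]
The derivative of this function is
\[
\dot W(t)=\sum_\iota\int dx\,\big(f_\iota\,\Sc B_\iota-(\rho'*f_\iota)\,B_\iota\big)(t,x).
\]
So $V+\dot W$ arises from $V$ by applying $\Sc$ to the densities of $V'$. Since
$W$ has compact support, multiplying the propagator of $V$ by $e^{iW(t)}$ does not
change $S[V]$. Hence $S[V]=S[\widetilde V]$, where
\begin{equation}\label{dress}
\widetilde V=e^{iW}Ve^{-iW}+\int_0^1ds\;e^{isW}\dot We^{-isW}.
\end{equation}

By Taylor expansion of the $f_\iota$, the function $W$ has the form
\eqref{interaction} with densities $w$ of size $b/\mu'$. Its commutator with an
interaction at scale $\mu'$ is again of that form. Another Taylor expansion shows
that a pair of densities $w,B$ gives rise to the densities
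\begin{equation}\label{comm}
\int dy\;y^m\;i\,[w(0,y),B],\qquad m=0,1,\dots
\end{equation}
By locality, the integration extends over $|y|=O(1/\mu')$. Each commutator with
$W$ therefore multiplies norms of densities by $O(b/\mu'^2)$. By \eqref{room},
\[
b/\mu'^2\leq b_0/\mu'^2=L^3\mu^{d-2}\leq L^{-7}.
\]
So we may expand \eqref{dress} in multiple commutators and omit the remainder
after finitely many terms.

If $B$ has size $b_0$, the densities \eqref{comm} have size $bb_0/\mu'^2$. If $B$
is averaged, so are the densities \eqref{comm}. To see this, note that
$\|R_\mu^{-k}wR_\mu^k\|=O(b/\mu')$ for integers $k\geq0$, and for $k=1/2$ by
interpolation. The integer values preserve (D1), and the value $1/2$ preserves
\eqref{D3}.

We apply this procedure first with $V'$ equal to the sum of all regular terms. It
produces averaged terms and new terms of size
\[
b_1=b_0^2/\mu'^2\leq L^6\mu'^{\,2d-2}.
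\]
We then apply it to the latter terms, and so on. Each round reduces the size of
the new terms by a factor $L^{-7}$, so after finitely many rounds they can be
omitted. We arrive at an equivalent interaction with densities of three kinds:
(a) averaged densities, (b) densities $\Sc B$ with $B$ of size $b_1$, and (c)
densities $\Sc B$ with $B$ regular at scale $\mu$.

\medskip
\emph{Step 3: Classification at scale $\mu'$.} The densities (a) satisfy (D1) at
scale $\mu'$, since $R_{\mu'}\leq R_\mu$. They satisfy (D2) at scale $\mu'$ by
\eqref{D3}, \eqref{drop} and (D1) at scale $\mu$. So they are dormant.

From the densities (b) we subtract their vacuum expectation values. This changes
$S[V]$ only by a phase. Condition (R1) at scale $\mu'$ holds because
$\|\partial^n\Sc B\|=O(b_1\mu'^n)$ and $b_1\leq\mu'^d$. For
$\Lambda^a\leq\nu\leq\mu'$, Lemma~\ref{scaling} bounds
$\|R_\nu^3(\Sc B-\omega(B))R_\nu^3\|$ by a multiple of
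\[
L^6\mu'^{\,2d-2}(\nu/\mu')^\gamma\leq L^6\nu^{2d-2}\leq\nu^d .
\]
Here we used $\gamma\geq2d-2$ and \eqref{room}. So these densities are regular.

In case (c) we put $X=\Sc_0B$. Condition (R2) for $\nu=\mu'$ implies
$\|R_{\mu'}^k(\partial^nX)R_{\mu'}^k\|=O(\mu'^{\,d+n})$. Hence
$\|X^jR_{\mu'}^{2kj}\|=O(\mu'^{\,dj})$ by \eqref{moments}. Let $X'$ be the part of
$X$ belonging to the spectral interval $[-K,K]$ with $K=L\mu'^d$, and let
$X''=X-X'$. Both operators are densities at scale $\mu'$. Since
$X''^{\,2}\leq K^{2-2j}X^{2j}$ for $j\geq1$,
\begin{equation}\label{tail}
\|X''R_{\mu'}^{2kj}\|=O(\mu'^dL^{1-j}).
\end{equation}
Moreover, $\|X''\|=O(L\mu^d)=O(L^{-1}\mu'^2)$. It follows that $\Sc_0X''$ is
dormant at scale $\mu'$. The density $\Sc_0X'=\Sc B-\Sc_0X''$ satisfies (R1)
because $\|X'\|\leq K$. It inherits (R2) from $B$ and \eqref{tail}, with a larger
exponent $k$. So it is regular, and the proof is complete.
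\end{proof}

We measure the distance of unitaries, up to phases, by
\[
\dist(S,S')=\min_{|\zeta|=1}\|R^{1/2}(S-\zeta S')R^{1/2}\| .
\]

\begin{proposition}\label{stable}
Let $V_p$ be an interaction of type $\Lambda$, depending on the parameter $p$.
Then
\begin{equation}\label{weak}
\dist(S[V_p],S[V_{p'}])=O\big(\Lambda^{2a}|p-p'|+\Lambda^{-M}\big).
\end{equation}
Moreover, there is a phase $\zeta$ such that $Z=S[V_p]-\zeta S[V_{p'}]$ satisfies
\begin{equation}\label{strong}
\|ZR^{1/2}\|+\|Z^*R^{1/2}\|=O\big(\Lambda^{3a/2}|p-p'|^{1/2}+\Lambda^{-M}\big).
\end{equation}
\end{proposition}

\begin{proof}
After $j_*$ applications of Lemma~\ref{step} we may assume that $V_p$ is of type
$\mu=\Lambda^a$. In the Schr\"odinger picture the Hamiltonian is $H-G_p(t)$, where
$G_p(t)=\sum_\iota\int dx\,f_\iota(t,x)B_\iota(0,x)$ is smooth in norm as a
function of $t$ and $p$. The regular terms have norm $O(\mu^2)$, and the dormant
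terms obey \eqref{dormant}. So for large $\Lambda$ one has
$\pm G_p(t)\leq H/2+C\mu^2$. The same bound holds for the derivatives with respect
to $t$ and $p$.

The operator $K(t)=H-G_p(t)+(C+1)\mu^2$ is therefore bounded above and below by
fixed multiples of $H+\mu^2$, and $\pm\dot K\leq C'K$. The propagator preserves the
domain of $H$. Along its orbits, the expectation value of $K$ has the expectation
value of $\dot K$ as its derivative. By Gronwall's inequality, the propagators and
their inverses are uniformly bounded in the norm $\|(H+\mu^2)^{1/2}\,\cdot\,\|$.

Now $H+1\leq H+\mu^2\leq\mu^2(H+1)$. For $Z=S[V_p]-S[V_{p'}]$, the preceding bound
and Duhamel's formula thus give
\[
\|R^{-1/2}ZR^{1/2}\|=O(\mu),\qquad\|R^{1/2}ZR^{1/2}\|=O(\mu^2|p-p'|),
\]
and likewise for $Z^*$. The second estimate is \eqref{weak}. The product of the
two bounds $\|R^{1/2}Z^*ZR^{1/2}\|$ and $\|R^{1/2}ZZ^*R^{1/2}\|$, which yields
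\eqref{strong}.
\end{proof}

\section{Construction of the scattering operators}

We choose $\eta>0$ so small that $d=\max_id_i+\eta<1+\gamma/2$ and that $D$ has no
eigenvalue in any of the intervals $(d_i,d_i+\eta)$. We put $a=\eta/6$. Equality
up to a phase factor is denoted by $\simeq$. By Lemma~\ref{scaling}, the densities
$\phi_{i,\Lambda}$ are regular at scale $\Lambda$.

\medskip
We begin with the convergence. Let $\Lambda\leq\Lambda'\leq2\Lambda$, and let
$\phi'_{i,\Lambda'}$ be built from operators $A_i'$ with the same properties as the
$A_i$. Then
\[
\phi'_{i,\Lambda'}=\phi_{i,\Lambda}+\Lambda^{-\eta}Y_i,\qquad
Y_i=\Lambda^{d_i+\eta}\,\delta_{1/\Lambda}
\big((\Lambda'/\Lambda)^{d_i}\delta_{\Lambda/\Lambda'}(A_i')-A_i\big).
\]
By \eqref{radial}, the operator in the large bracket is mapped by $v$ into the
spectral subspace $D\geq d_i+\eta$. So $Y_i$ is regular at scale $\Lambda$, again by
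Lemma~\ref{scaling}, uniformly in $\Lambda'$. That lemma also gives
$\|R^3Y_iR^3\|=O(1)$. Hence $R^3\phi_{i,\Lambda}R^3$ converges in norm, which
defines $\phi_i$ as a form on the domain of $H^3$.

We apply \eqref{strong} to the interaction with densities $\phi_{i,\Lambda}$, $Y_i$
and test functions $g_i$, $pg_i$, comparing $p=0$ with $p=\Lambda^{-\eta}$. The
right hand side is $O(\Lambda^{-\eta/4})$, which is summable along $\Lambda=2^n$. So
there are phases $\zeta_\Lambda(g)$ such that $\zeta_\Lambda(g)S_\Lambda(g)$ and
its adjoint converge strongly. The limit $S(g)$ is unitary. Up to a phase, it does
not depend on the choice of the $A_i$. If $\supp g$ lies in an open double cone
$\Oc$, then $S_\Lambda(g)\in\A(\Oc)$ for large $\Lambda$. Hence $S(g)\in\A(\Oc)$.

\medskip
Next we identify the first order. We apply \eqref{weak} with the test functions
$sg_i$, $pg_i$, where $|s|\leq1$, and compare $p=0$ with $p=s\Lambda^{-\eta}$.
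Summing over dyadic multiples of $\Lambda$, we get
\[
\dist(S(sg),S_\Lambda(sg))=O\big(|s|\Lambda^{-2\eta/3}+\Lambda^{-M}\big).
\]
On the other hand, $S_\Lambda(sg)=1+is\int dt\,V_{\Lambda,g}(t)+O(s^2\Lambda^4)$. We
put $\Lambda=|s|^{-1/5}$ and $M=10$. It follows that, as forms on the domain of
$H^3$,
\begin{equation}\label{first}
S(sg)\simeq1+is\sum_i\int d^2z\;g_i(z)\,\phi_i(z)+o(s),\qquad s\to0 .
\end{equation}

\medskip
The operators $S_\Lambda(g)$ are covariant under translations. They are not
covariant under boosts, and we have to show that this defect disappears in the
limit. Let $U(\theta)$ implement the flow of $\xi=x\partial_t+t\partial_x$, let
$g_\theta$ be the transported test functions, and let
$V_\theta=V_{\Lambda,g_\theta}$. We restrict $\theta$ to a compact interval. The
derivative of $U(\theta)\phi_{i,\Lambda}U(\theta)^*$ at $\theta=0$ is denoted by
$\phi^\circ_{i,\Lambda}$. Differentiation gives
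\[
U(\varepsilon)^*\,V_{\theta+\varepsilon}(t)\,U(\varepsilon)
=V_\theta(t)-\varepsilon\sum_i\int dx\,\big(g_{\theta,i}\,\phi^\circ_{i,\Lambda}
+\xi(g_{\theta,i}\,\phi_{i,\Lambda})\big)(t,x)+O(\varepsilon^2\Lambda^4).
\]
Since $(D_+-D_-)v_i=0$, Lemma~\ref{scaling} shows that
$\Lambda^\eta\phi^\circ_{i,\Lambda}$ is regular at scale $\Lambda$.

The terms involving $\xi$ add up to $\dot I(t)$, where
$I(t)=\sum_i\int dx\;x\,(g_{\theta,i}\,\phi_{i,\Lambda})(t,x)$. Let $S(t,t')$ be the
propagator of $V_\theta$. The integral of the derivative of
$S(\infty,t)I(t)S(t,-\infty)$ vanishes. So adding $\varepsilon\dot I$ to $V_\theta$
has, in first order, the same effect on $S[V_\theta]$ as adding $\varepsilon$ times
\[
i[V_\theta,I](t)=\tfrac12\sum_{i,j}\iint dx\,dy\;(y-x)\,
g_{\theta,i}(t,x)\,g_{\theta,j}(t,y)\;
i\,[\phi_{i,\Lambda}(t,x),\phi_{j,\Lambda}(t,y)].
\]
The second order errors are $O(\varepsilon^2\Lambda^6)$. By Taylor expansion, the
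commutator is an interaction whose densities $B$ are localized at scale $\Lambda$
and satisfy $\|\partial^nB\|=O(\Lambda^{2d-2-\eta+n})$. The estimate for case (b)
in Lemma~\ref{step} shows that $\Lambda^\eta(B-\omega(B))$ is regular.

Altogether, there is an interaction $Z_\theta$ of type $\Lambda$ such that
\[
U(\varepsilon)^*S_\Lambda(g_{\theta+\varepsilon})U(\varepsilon)\simeq
S[V_\theta+\varepsilon\Lambda^{-\eta}Z_\theta]+O(\varepsilon^2\Lambda^6+\Lambda^{-M}).
\]
We take $|\varepsilon|$ of order $\Lambda^{-7}$ and $M=8$. By \eqref{weak}, the
distance of this operator from $S_\Lambda(g_\theta)$ is
$|\varepsilon|\,O(\Lambda^{-2\eta/3}+\Lambda^{-1})$. Conjugation with $U(\theta)$
changes distances by a bounded factor, since
$U(\theta)HU(\theta)^*\leq e^{|\theta|}H$. Adding up the steps from $0$ to $\theta$
and letting $\Lambda\to\infty$, we obtain
$U(\theta)S(g)U(\theta)^*\simeq S(g_\theta)$.

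\medskip
We turn to factorization. Suppose that a line $t=\mathrm{const}$ separates
$\supp P$, lying above it, from $\supp Q$. Then the operators $S_\Lambda$ satisfy
\eqref{causal} exactly. Hence
\begin{equation}\label{proj}
S(P+N)\,S(N)^{-1}S(Q+N)=\alpha(N|P,Q)\,S(P+Q+N)
\end{equation}
with some phase $\alpha(N|P,Q)$. By covariance, the same is true if the supports
are separated by any spacelike straight line.

Now let $P\succ Q$ be arbitrary. Each point of $\supp P$ is later than each given
point of $\supp Q$ in some Lorentz frame. By compactness, sufficiently fine
partitions of unity yield decompositions $P=\sum_kP_k$ and $Q=\sum_lQ_l$ such that
\eqref{proj} holds for all pairs $P_k,Q_l$ and all $N$. One has
\begin{multline*}
S(P_1+P_2+N)\,S(N)^{-1}S(Q+N)\\
=S(P_2+P_1+N)\,S(P_1+N)^{-1}\;S(P_1+N)\,S(N)^{-1}S(Q+N).
\end{multline*}
So \eqref{proj} extends to sums in $P$, and similarly to sums in $Q$, as in
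\cite[Lemma~6.1]{BF21}. It thus holds for all $P\succ Q$. For any decompositions
obtained from partitions of unity, one finds
\begin{equation}\label{cocycle}
\alpha(N|P,Q)=\prod_{k,l}\alpha\Big(N+\sum_{k'<k}P_{k'}+\sum_{l'<l}Q_{l'}\,\Big|\,P_k,Q_l\Big).
\end{equation}

Finally, we show that $\alpha(N|P,Q)=\alpha(N|Q,P)$ if the supports of $P$ and $Q$
are spacelike separated. In terms of $S_N(P)=S(N)^{-1}S(N+P)$, this means that
$S_N(P)$ and $S_N(Q)$ commute. By \eqref{cocycle} we may assume that, in some
Lorentz frame, the supports lie in squares of side $\tau$ whose centers are on the
line $t=0$ and more than $20\tau$ apart. Relation \eqref{proj} implies
\begin{equation}\label{relative}
S_{N+K}(P)\simeq
\begin{cases}
S_N(P)&\text{if }K\succ P,\\
S_N(K)^{-1}S_N(P)\,S_N(K)&\text{if }P\succ K.
\end{cases}
\end{equation}
The second line allows us to remove from $N$ any part supported in $t<-\tau$, at
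the price of the same conjugation for $P$ and for $Q$. So let $N$ vanish for
$t<-2\tau$. By the first line, $N$ may be cut off in $S_N(P)$ outside a small
neighborhood of the past of $\supp P$. Thus $S_N(P)$ is localized in the double
cone of radius $10\tau$ around the center of its square. The same holds for
$S_N(Q)$, and the two operators commute by locality. We collect these results.

\begin{proposition}\label{summary}
For each $g$, the operators $S_\Lambda(g)$ converge strongly, after
multiplication with suitable phases, to a unitary $S(g)$. It is localized in every
open double cone containing $\supp g$. Up to phases, these unitaries are independent
of the choice of the $A_i$, are Poincar\'e covariant, and have the first order term
\eqref{first}. They satisfy \eqref{proj} for all $N$ and all $P\succ Q$. The phases
$\alpha$ obey \eqref{cocycle} and are symmetric in $P,Q$ if the supports are
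spacelike separated.
\end{proposition}

\section{Fixing the phases}

The multiples of the identity which we have discarded contain the divergent vacuum
energy. We now show that it need not be computed. The following theorem is our main
result.

\begin{theorem}\label{main}
Let a two-dimensional conformal net satisfy the standing assumption, and let
$\phi_i$ be finitely many hermitian scalar primary fields with dimensions
$0<d_i<1+\gamma/2$. The phases of the unitaries $S(g)$ in
Proposition~\ref{summary} can be chosen such that $S(0)=1$ and
\[
S(P+N)\,S(N)^{-1}S(Q+N)=S(P+Q+N)
\]
for all tuples $N,P,Q$ of real test functions with $P\succ Q$.
\end{theorem}

The proof follows the plan of \cite[Sec.~6]{BF21}. One trivializes finitely many of
the phases $\alpha$ by cutting the test functions into pieces and then appeals to
compactness. That article assumes more than two spacetime dimensions, so we give
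the argument in full. The first part becomes shorter here because the causal
structure is fixed. We start from an arbitrary choice of phases with $S(0)=1$.

\begin{lemma}\label{finite}
Let finitely many triples $N,P,Q$ with $P\succ Q$ be given. There are unitaries
$S'(g)\simeq S(g)$ with $S'(0)=1$ which satisfy \eqref{causal} for these triples.
\end{lemma}

\begin{proof}
We express $S(g)$, up to a phase, by operators which are localized in small regions,
and take that expression as the definition of $S'(g)$. Let $\tau>0$. By a fixed
partition of unity in time we write $g=\sum_jg^j$, with $g^j$ supported in
$|t-j\tau|<\tau$. Since $g^{j+1}\succ\sum_{j'<j}g^{j'}$, relation \eqref{proj} gives
\begin{equation}\label{slabs}
S(g)\simeq\prod_jS(g^{j+1}+g^j)\,S(g^j)^{-1},
\end{equation}
where larger values of $j$ stand to the left.

Each argument $f$ on the right hand side is supported in a time slab of height
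$3\tau$. By a fixed partition of unity in space we write $f=\sum_kf_k$, with $f_k$
supported in $|x-10k\tau|<6\tau$. Let $f^{(0)}$, $f^{(2)}$ and $f^{(1)}$ be the sums
over $k\equiv0$ modulo $4$, over $k\equiv2$ modulo $4$, and over odd $k$,
respectively. The supports of $f_k$ and $f_{k+2}$ have spatial distance at least
$8\tau$. So $f^{(0)}$ and $f^{(2)}$ are spacelike separated, and
\begin{equation}\label{layers}
S(f)\simeq S(f^{(0)}+f^{(1)})\,S(f^{(1)})^{-1}\,S(f^{(2)}+f^{(1)}).
\end{equation}
Each of these three arguments is a sum of clusters, consisting of one or three
consecutive $f_k$, which lie in mutually spacelike double cones. We replace the
corresponding operator by the product of the commuting operators of its clusters.

Inserting this into \eqref{slabs} defines $S'(g)\simeq S(g)$. It is a product of
layers, six for each $j$. Each layer is a product of commuting factors
$S(\psi g)^{\pm1}$. The functions $\psi$ do not depend on $g$, and each factor is
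localized in a double cone of diameter $O(\tau)$ containing $\supp\psi$. Let
$\alpha'$ be the phases in \eqref{proj} which belong to $S'$. They too obey
\eqref{cocycle} and are symmetric for spacelike supports.

In the given triples, the supports of $P$ and $Q$ have a distance larger than some
$\ell>0$. By \eqref{cocycle}, it suffices to prove $\alpha'(N|P,Q)=1$ for arbitrary
$N$ and for $P\succ Q$ supported in squares of side $\tau$, the supports having
distance larger than $\ell$. Let $t_P$, $t_Q$ be the time coordinates of the centers.
There are three cases.

If $t_P-t_Q>5\tau$, all layers affected by $P$ stand to the left of all layers
affected by $Q$. Then \eqref{causal} holds for $S'$ by cancellation.

If $t_Q-t_P>5\tau$, one also has $Q\succ P$. So the supports are spacelike separated,
and $\alpha'(N|P,Q)=\alpha'(N|Q,P)=1$ by the first case.

If $|t_P-t_Q|\leq5\tau$, the affected layers lie in a block of consecutive layers
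whose number is bounded independently of $\tau$. Let $Y(g)$ be the product of the
layers in this block. In $Y(N+P)Y(N)^{-1}$ we cancel factors from the inside out,
layer by layer, using locality. The factors which remain are localized within a
distance $O(\tau)$ of $\supp P$. If $\tau$ is sufficiently small compared with
$\ell$, they do not change when $N$ is replaced by $N+Q$. Thus
$Y(N+P)Y(N)^{-1}=Y(N+P+Q)Y(N+Q)^{-1}$. The layers outside the block are the same for
all four arguments, so \eqref{causal} holds for $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the maps $\zeta$ from the tuples of test functions to the unit circle which
satisfy $\zeta(0)=1$. By Tychonoff's theorem they form a compact space under
pointwise convergence. For each triple, the maps for which the operators
$\zeta(g)S(g)$ satisfy \eqref{causal} form a closed subset. By Lemma~\ref{finite},
any finitely many of these subsets have a common point. So all of them do.
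\end{proof}

With exact factorization at hand, the passage to constant couplings is the algebraic
adiabatic limit of \cite{BrF}.

\begin{corollary}\label{net}
Let $\lambda=(\lambda_i)$ be any real coupling constants. For a double cone $\Oc$,
choose $N$ equal to $\lambda$ near the closure of $\Oc$, and let $\A_\lambda(\Oc)$
be the von Neumann algebra generated by the operators $S_N(g)$ with
$\supp g\subset\Oc$. Up to canonical isomorphisms, these algebras do not depend on
$N$. They form an isotonous local net on which the proper orthochronous Poincar\'e
group acts covariantly by automorphisms.
\end{corollary}

\begin{proof}
The relations \eqref{relative} now hold exactly. The difference of two choices $N,N'$
is a sum of a function vanishing near the past of $\Oc$ and a function vanishing near
its future. So a single unitary transforms all $S_N(g)$ into $S_{N'}(g)$. The
resulting isomorphisms are determined on the generators. They are therefore
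compatible with each other and with inclusions. Locality follows from \eqref{causal}.

A Poincar\'e transformation maps $S(g)$ to $c(g)S(g')$, where $g'$ is the transported
function and $c(g)$ is a phase. Both families of operators obey \eqref{causal}, hence
so does $c$. The quotient $c(N+g)/c(N)$ is thus the same for all choices of $N$. So
the adjoint action of the Poincar\'e group is compatible with the canonical
isomorphisms and defines an action on the net.
\end{proof}

\section{Conclusions}

We have given an operator meaning to the perturbation of a two-dimensional conformal
theory by relevant fields in the range \eqref{range}. The construction requires no
Lagrangian, no integrability and no smallness of the coupling. By the appendix, it
applies to the $\phi_{1,3}$ perturbations of all unitary minimal models, to the Ising
field theory and to the sine-Gordon model with $0<\beta^2<8\pi$. As in \cite{BF21},
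the analytic part of the problem was solved only up to phases, and the phases were
restored by a cohomological argument.

\medskip
Several questions remain open. We have not constructed vacuum states on the nets
$\A_\lambda$. So we have no statement on masses or particle scattering, and no
comparison with the Euclidean constructions. Relevant fields outside the range
\eqref{range} are expected to need operator valued counterterms in general and are
not covered. Finally, the phases supplied by Tychonoff's theorem need not be
continuous or Poincar\'e invariant. As Corollary~\ref{net} shows, this does not
affect the covariance of the net.

\appendix
\section*{Appendix}

We verify here the standing assumption for the models mentioned in the text.
Condition (i) can be read off from their known characters, so we consider condition
(ii). By dilation covariance it suffices to treat $r=1$ and all $\mu$. The condition
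clearly passes to covariant subnets, restricted to their vacuum spaces.

\medskip
\emph{Free fermions.} Consider finitely many complex free fermions $\psi$ on each
light ray. Let $\chi$ be a real test function which is equal to $1$ on $[-1,1]$ and
satisfies $\sum_n\chi(x+2\pi n)^2=1$. The functions
$(2\pi)^{-1/2}\chi(x)e^{ikx}$, $k\in\mathbb Z+1/2$, are orthonormal. Their closed
span contains all functions supported in $[-1,1]$. So the corresponding smeared
fields $b_k$ obey the relations of the modes of a fermion on a circle, and they
generate an algebra containing the observables in $\Oc_1$.

We label the modes such that $b_k$ and $b_{-k}^*$ lower the energy for large $k>0$.
Since the Fourier transform of $\chi$ decreases rapidly, so do $\|b_kE_\mu\|$ and
$\|b_{-k}^*E_\mu\|$. Hence the circle Hamiltonian
$\sum_{k>0}k\,(b_k^*b_k+b_{-k}b_{-k}^*)$, summed over all species, has uniformly
bounded expectation values in the unit vectors in the range of $E_\mu$. These vectors
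therefore induce density matrices in the Fock representation of the modes. As $\mu$
is arbitrary, the modes generate a type I factor. The circle Hamiltonian has compact
resolvent on its Fock space, so for fixed $\mu$ the density matrices form a precompact
set in the trace norm.

It follows that the restrictions of these states to $\A(\Oc_1)$ lie within distance
$\varepsilon$ of finitely many vector states given by $Y\Omega$ with
$Y\in\A(\Oc_1)'$. Each of the latter is dominated by $\|Y\|^2\omega$. This proves (ii).

\medskip
\emph{Extensions.} Let $\B\subset\A$ be a subnet which contains the stress tensor and
satisfies (ii) on its own vacuum space. Let $X\in\B(\Oc_1)$ with $0\leq X\leq1$. From
$X\leq2E_\mu XE_\mu+2H/\mu$ one obtains on that space, for any $\varepsilon>0$,
\[
X\leq\varepsilon(H+1)+C_\varepsilon\,\omega(X).
\]
By Lemma~\ref{local}(i), which does not use the standing assumption, $H$ may be
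replaced here by $h$. This operator is affiliated with $\B(\Oc_2)$, and that algebra
is faithfully represented on the vacuum space of $\B$. So the inequality with $h$
also holds on the Hilbert space of $\A$. There $h\leq2H+\mathrm{const}$ by
\eqref{qei}. Thus (ii) holds on this larger space for the elements of $\B$.

If the inclusion has finite index, the vacuum preserving conditional expectation
$\mathcal E$ onto $\B(\Oc_1)$ satisfies the Pimsner--Popa bound $X\leq C\mathcal E(X)$
for positive $X\in\A(\Oc_1)$. So $\A$ satisfies (ii).

The same conclusion holds if $\B$ is the fixed point net of a circle group of internal
symmetries which is implemented on $\A(\Oc_1)$ by a strongly continuous group of
unitaries $u_\theta\in\B(\Oc_r)$, for some $r$. Indeed, (ii) for $\B$ gives
$\|(u_\theta-1)E_\mu\|\leq\varepsilon$ for $|\theta|\leq\theta_0$. Averaging over these
$\theta$, one gets
$\|E_\mu XE_\mu\|\leq2\varepsilon+(\pi/\theta_0)\|E_\mu\mathcal E(X)E_\mu\|$ for
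$0\leq X\leq1$, where $\mathcal E$ is now the mean over the circle.

\medskip
\emph{Minimal models.} The Virasoro net with central charge $1-6/m(m+1)$, $m\geq3$, is
a subnet of a free fermion net by the coset construction \cite{GKO}. The corresponding
two-dimensional models contain the product of two such nets with finite index
\cite{KL}. So they satisfy the standing assumption. In the Ising model the spin and
energy fields have dimensions $1/8$ and $1$, and $\gamma=1/8$. Both fields satisfy
\eqref{range}.

The field $\phi_{1,3}$ belongs to the subnet which is the Longo--Rehren extension
\cite{LR} by the Virasoro sectors $(1,s)$ with $s$ odd. In this subnet its dimension
$2(m-1)/(m+1)$ is the smallest positive one. Since it is less than $2$, condition
\eqref{range} holds for every $m$.

\medskip
\emph{Sine-Gordon model.} The net of a $U(1)$ current is a subnet of a free fermion
net. The product of two such nets has a local extension, generated by the vertex
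operators $e^{\pm i\beta\varphi}$ of dimension $\beta^2/4\pi$ \cite{AGT}. The current
net is its fixed point net under a circle group, which is locally implemented by Weyl
operators of the current. So the extension satisfies the standing assumption, and so
does its subnet of invariants under $\varphi\mapsto-\varphi$. This subnet contains
$\cos\beta\varphi$ but not the currents. For $\beta^2<8\pi$ it has
$\gamma=\beta^2/4\pi$, and condition \eqref{range} holds.

\end{document}
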